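\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=false]{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Resolvent Stability via Optimal Transport]{Resolvent and Eigenfunction Stability for the Faber-Krahn Inequality via Optimal Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\W\subset\R^n$ be a bounded open set with the volume of the unit ball $B$. Allen, Kriventsov, and Neumayer proved that the Faber-Krahn deficit $\lambda_1(\W)-\lambda_1(B)$ bounds the squared $L^\infty\to L^2$ distance from the Dirichlet resolvent of $\W$ to that of a unit ball, as well as the squared $L^2$ distance between $k$th eigenfunctions. We give a short, direct proof of both theorems by testing the torsion equation against a Brenier map. The proof uses no free boundary regularity, no compactness argument, and no earlier stability theorem. It also yields the sharp quantitative Faber-Krahn inequality, and shows that $L^\infty$ may be replaced by $L^p$ for any $p>n$.
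\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and let $\W\subset\R^n$ be open and bounded. We write $0<\lambda_1(\W)\le\lambda_2(\W)\le\dots$ for the eigenvalues of the Dirichlet Laplacian on $\W$, and $\{u_{\W,k}\}$ for a corresponding $L^2$-orthonormal basis of eigenfunctions. Functions in $H^1_0(\W)$ are always extended by zero. Let $B(x)$ be the unit ball centered at $x$, and set $B=B(0)$ and $\omega_n=|B|$. The Faber-Krahn inequality states that
\[
\lambda_1(\W)\ge\lambda_1(B)\qquad\text{if }|\W|=\omega_n .
\]

The stability problem asks in what sense a set with small deficit $\lambda_1(\W)-\lambda_1(B)$ resembles a ball. Brasco, De Philippis, and Velichkov \cite{BDV} showed that the deficit controls the square of the asymmetry $\inf_x|\W\triangle B(x)|$. Sharp estimates followed for the first eigenfunction \cite{AKN1,AKN2} and for the higher eigenvalues \cite{BLNP}. This paper gives a new proof of the two main theorems of Allen, Kriventsov, and Neumayer in \cite{AKN}. The first concerns all of the eigenfunctions.

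\begin{theorem}\label{thm:efn}
Fix $n\ge2$ and $k\in\mathbb N$. There is $c_{n,k}>0$ with the following property. For every bounded open set $\W\subset\R^n$ with $|\W|=\omega_n$, there are a point $x_\W\in\R^n$ and an $L^2$-normalized eigenfunction $u_{B(x_\W),k}$ of $B(x_\W)$ with eigenvalue $\lambda_k(B)$ such that
\[
\lambda_1(\W)-\lambda_1(B)\ge c_{n,k}\int_{\R^n}|u_{\W,k}-u_{B(x_\W),k}|^2 .
\]
\end{theorem}

It is a consequence of the second, which concerns the resolvent. Denote by $u_\W^f=(-\Delta_\W)^{-1}f$ the weak solution in $H^1_0(\W)$ of $-\Delta u=f$ in $\W$.

\begin{theorem}\label{thm:main}
Fix $n\ge 2$. There is $c_n>0$ such that for every bounded open set $\W\subset\R^n$ with $|\W|=\omega_n$, there is a point $x_\W\in\R^n$ for which
\[
\lambda_1(\W)-\lambda_1(B)\ge c_n\big\|(-\Delta_\W)^{-1}-(-\Delta_{B(x_\W)})^{-1}\big\|^2_{L^\infty\to L^2}.
\]
\end{theorem}

In both theorems $x_\W$ is the truncated barycenter of section~\ref{ssec:bary}, which depends only on $\W$. The version used in \cite{AKN} works as well; see Remark~\ref{rem:center}. Our constant $c_n$ is explicit. The exponent $2$ is optimal by the examples in \cite{AKN}. That paper also asks whether $L^\infty$ can be replaced by $L^p$, and in Appendix~\ref{app} we show that it can when $p>n$.

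To our knowledge, the only earlier proof of these theorems is the one in \cite{AKN}. It follows the selection principle of Cicalese and Leonardi \cite{CL}. One constructs minimizers of a penalized functional, derives their Euler-Lagrange equation, proves their regularity using boundary Harnack principles and Alt-Caffarelli theory, and concludes with a second variation estimate. For the asymmetry, Guerra, Machado, and Ramos \cite{GMR} recently found a proof without the selection principle. It combines an analysis of the level sets of the torsion function with the strong quantitative isoperimetric inequality, a non-sharp stability estimate, and a reduction to sets of bounded diameter. None of these tools is used below, and we recover the asymmetry estimate in Remark~\ref{rem:asym}.

\subsection*{Discussion of the Proofs}
Let $w_\W=u_\W^1$ be the torsion function, and set
\[
T(\W)=\int w_\W,\qquad \delta(\W)=T(B)-T(\W).
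\]
As in \cite{BDV,AKN}, the Kohler-Jobin inequality lets us work with $\delta(\W)$ in place of the Faber-Krahn deficit. Let $\Pi(x)=x/\max\{1,|x|\}$ be the projection onto $\overline B$. Since $\na w_B=-\Pi/n$ in $B$, the quantity
\[
\E(\W)=\int_\W\Big|\na w_\W+\frac{\Pi}{n}\Big|^2
\]
measures how far $\W$ is from $B$. We prove Theorem~\ref{thm:main} in two steps. The first is that $\frac94\E(\W)$ bounds the squared distance between the resolvents of $\W$ and $B$. This takes only the maximum principle, the Dirichlet principle, and integration by parts. The second is the following estimate.

\begin{theorem}\label{thm:transport}
There is $C_n>0$ such that $\E(\W)\le C_n\,\delta(\W)$ for every bounded open set $\W\subset\R^n$ with $|\W|=\omega_n$ and $x_\W=0$.
\end{theorem}

Here is the idea when $\W$ lies in a fixed large ball and has barycenter zero. Let $Y$ be the Brenier map from $\W$ to $B$, and take norms in $L^2(\W)$. Because $\dv Y\ge n$, expanding a square gives $\|Y+n\na w_\W\|^2\le n^2\delta(\W)$. Moreover,
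\begin{equation}\label{eq:idea}
c\,\|x-Y\|^2\le\int_\W(x-Y)\cdot Y\le\int_\W(x-Y)\cdot(Y+n\na w_\W)\le n\,\delta(\W)^{1/2}\,\|x-Y\| .
\end{equation}
The middle inequality is again $\dv Y\ge n$. The first is a Poincar\'e inequality for the inverse of $Y$, which is defined on the ball, so the roughness of $\W$ plays no role. Thus both $x$ and $-n\na w_\W$ are within $C\delta(\W)^{1/2}$ of $Y$. To treat general sets, we first compress $\R^n$ into a large ball.

The new points are the chain \eqref{eq:idea} and the passage from $\E$ to the resolvent. Several of the ingredients come from earlier work.
\begin{itemize}
\item The bound on $Y+n\na w_\W$ is an instance of the transport method of Cordero-Erausquin, Nazaret, and Villani \cite{CNV}. The Saint-Venant inequality is a limiting case of the inequalities treated there.
\item Stability was extracted from the arithmetic-geometric mean inequality for a Brenier map by Figalli, Maggi, and Pratelli \cite{FMP}. Our Lemma~\ref{lem:coercive} is closest to the work of Cordero-Erausquin \cite{CE}, who applies a Poincar\'e inequality with quadratic-linear growth on the side of the reference measure. Lemma~\ref{lem:poincare} is a variant of the weighted inequalities in \cite{BS}.
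\item The truncated barycenter, the pointwise bound \eqref{eq:comparison}, and the idea of applying the resolvent estimate to eigenfunctions are from \cite{AKN}.
\item Comparing $\W$ and $B$ through $\W\cap B$, with the competitor $\min\{w_\W,w_B\}$, is a device from \cite{BLNP}.
\end{itemize}

\subsection*{Organization of the Paper}
Section~\ref{sec:prelim} collects the classical results we use and defines $x_\W$. In section~\ref{sec:resolvent} we estimate the resolvent in terms of $\E$. In section~\ref{sec:main} we deduce Theorems~\ref{thm:efn} and~\ref{thm:main} from Theorem~\ref{thm:transport}, whose proof occupies section~\ref{sec:transport}. The appendix is not needed for any of these results.

\section{Preliminaries}\label{sec:prelim}

From now on, $\W$ is a bounded open set with $|\W|=\omega_n$, and we abbreviate $w=w_\W$, $\delta=\delta(\W)$, and $\E=\E(\W)$. We write $B_r$ for the ball of radius $r$ about the origin, $\|\cdot\|_p$ for the norm of $L^p(\R^n)$, and $\|A\|$ for the operator norm of a matrix $A$.

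\subsection{The torsion function}
Testing the equation of $w$ with $w$ gives $T(\W)=\int|\na w|^2$. For the ball,
\[
w_B=\frac{(1-|x|^2)^+}{2n},\qquad T(B)=\frac1{n^2}\int_B|x|^2=\frac{\omega_n}{n(n+2)}.
\]
Talenti's theorem \cite{Tal} gives $0\le w\le 1/(2n)$ and the Saint-Venant inequality $\delta\ge0$.

If $D\subset U$ are bounded open sets and $f\ge0$, then $u_D^f\le u_U^f$ by the maximum principle. Applying this to $1+f$ and $1-f$, we get
\begin{equation}\label{eq:comparison}
|u_U^f-u_D^f|\le w_U-w_D\qquad\text{whenever }\|f\|_\infty\le1 .
\end{equation}

The Kohler-Jobin inequality \cite{KJ,Bra} states that $T(\W)\lambda_1(\W)^{(n+2)/2}\ge T(B)\lambda_1(B)^{(n+2)/2}$. Since $s^{-\alpha}\ge1-\alpha(s-1)$ for $s,\alpha>0$, it implies
\begin{equation}\label{eq:KJ}
\delta\le\frac{\omega_n}{2n\lambda_1(B)}\big(\lambda_1(\W)-\lambda_1(B)\big).
\end{equation}

\subsection{Optimal transport}
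The distributional Hessian of a convex function $\varphi:\R^n\to\R$ is a measure with values in the positive semidefinite matrices, and so are its absolutely continuous and singular parts. We denote the density of the absolutely continuous part by $\na^2\varphi$. Thus, for a standard mollifier $\eta_\e$, the function $\varphi_\e=\varphi*\eta_\e$ satisfies
\begin{equation}\label{eq:mollify}
D^2\varphi_\e=(\na^2\varphi)*\eta_\e+P_\e\qquad\text{with }P_\e\ge0 .
\end{equation}
We use the theorem of Brenier \cite{Bre} together with McCann's form of the Monge-Amp\`ere equation \cite{McC}; see \cite[Theorems 2.12 and 4.8]{Vil}.

\begin{theorem}\label{thm:brenier}
Let $\rho_0,\rho_1\ge0$ be compactly supported functions on $\R^n$ with the same finite positive integral. There are convex Lipschitz functions $\varphi,\psi:\R^n\to\R$ such that $\na\varphi$ pushes $\rho_0\,dx$ forward to $\rho_1\,dx$, and
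\begin{align*}
\na\psi\circ\na\varphi=\mathrm{id}\quad\text{and}\quad\rho_0&=\rho_1(\na\varphi)\det\na^2\varphi&&\text{a.e. on }\{\rho_0>0\},\\
\rho_1&=\rho_0(\na\psi)\det\na^2\psi&&\text{a.e. on }\{\rho_1>0\}.
\end{align*}
\end{theorem}

\subsection{The truncated barycenter}\label{ssec:bary}
Fix the dimensional constants
\begin{equation}\label{eq:constants}
C_0=2^{2n+5},\qquad R=1+8(n+1)C_0,\qquad C_1=16\,C_0(R+1).
\end{equation}
Define $q\in C^2([0,\infty))$ by $q(0)=0$, $q'(t)=t$ for $t\le R$, and $q'(t)=2R-R^2/t$ for $t\ge R$. Let
\[
X(x)=\na\big(q(|x|)\big)=q'(|x|)\frac{x}{|x|}.
\]
Then $X$ is a $C^1$ diffeomorphism of $\R^n$ onto $B_{2R}$ and equals the identity on $B_R$. The matrix $DX$ is symmetric, and its eigenvalues $q''(|x|)$ and $q'(|x|)/|x|$ lie in $(0,1]$. In particular $\dv X\le n$.

The function $a\mapsto\int_\W q(|x-a|)\,dx$ is strictly convex and coercive. We call its minimizer the \emph{truncated barycenter} $x_\W$. It commutes with translations, and
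\begin{equation}\label{eq:center}
\int_\W X=0\qquad\text{if }x_\W=0 .
\end{equation}

\section{Resolvent Estimates from the Torsion Function}\label{sec:resolvent}

This section makes no assumption on the position of $\W$. We first show that $\E$ controls both torsion functions on $\W\triangle B$.

\begin{lemma}\label{lem:outside}
We have $\displaystyle\int_{B\setminus\W}w_B+\int_{\W\setminus B}w\le\frac n2\,\E$.
\end{lemma}

\begin{proof}
Since $|\W\setminus B|=|B\setminus\W|$ and $|\Pi|=1$ outside $B$,
\[
\int_\W|\Pi|^2=\int_B|x|^2+\int_{B\setminus\W}(1-|x|^2)=n^2T(B)+2n\int_{B\setminus\W}w_B .
\]
Next, $\dv\Pi=n$ in $B$ and $\dv\Pi=(n-1)/|x|\le n-1$ outside $B$, so
\[
\int_\W\Pi\cdot\na w=-\int_\W w\dv\Pi\ge-nT(\W)+\int_{\W\setminus B}w .
\]
Expanding the square in $\E$ now gives $\E\ge\delta+\frac2n\int_{B\setminus\W}w_B+\frac2n\int_{\W\setminus B}w$, and $\delta\ge0$.
\end{proof}

Let $D=\W\cap B$, with $w_D=0$ if $D$ is empty, and define
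\[
\Phi=(w-w_D)+(w_B-w_D)\in H^1(\R^n).
\]

\begin{proposition}\label{prop:resolvent}
If $\|f\|_\infty\le1$, then $|u_\W^f-u_B^f|\le\Phi$ almost everywhere. Moreover, $\|\Phi\|_2\le\frac32\,\E^{1/2}$.
\end{proposition}

\begin{proof}
The first claim is \eqref{eq:comparison} for the pairs $D\subset\W$ and $D\subset B$.

\emph{Step 1: The gradient of $\Phi$.} The function $\min\{w,w_B\}$ belongs to $H^1_0(D)$, as one sees by approximating $w$ and $w_B$ by nonnegative functions with compact support in $\W$ and $B$. Hence
\[
\Phi-|w-w_B|=2\big(\min\{w,w_B\}-w_D\big)\in H^1_0(D).
\]
Since $\Phi$ is harmonic in $D$, the Dirichlet principle gives
\[
\int_D|\na\Phi|^2\le\int_D|\na(w-w_B)|^2=\int_D\Big|\na w+\frac\Pi n\Big|^2 .
\]
Almost everywhere outside $D$, we have $(\Phi,\na\Phi)=(w,\na w)$ on $\W\setminus B$, $(\Phi,\na\Phi)=(w_B,-\Pi/n)$ on $B\setminus\W$, and $(\Phi,\na\Phi)=(0,0)$ elsewhere. Therefore
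\begin{equation}\label{eq:gradPhi}
\na\Phi=V-\frac{\Pi}{n}\,\chi_{\W\triangle B}\qquad\text{with }\|V\|_2^2\le\E .
\end{equation}

\emph{Step 2: Integration by parts.} We use $\dv\Pi\ge n\chi_B$ and $|\Pi|\le1$, then \eqref{eq:gradPhi} and Lemma~\ref{lem:outside}:
\[
n\int_B\Phi^2\le\int\Phi^2\dv\Pi=-2\int\Phi\,\Pi\cdot\na\Phi\le2\|\Phi\|_2\,\E^{1/2}+\frac2n\int_{\W\triangle B}\Phi\le2\|\Phi\|_2\,\E^{1/2}+\E .
\]
Outside the ball, $w\le1/(2n)$ and Lemma~\ref{lem:outside} give $\int_{\R^n\setminus B}\Phi^2=\int_{\W\setminus B}w^2\le\E/4$. As $n\ge2$, we conclude that $\|\Phi\|_2^2\le\|\Phi\|_2\,\E^{1/2}+\frac34\E$. This quadratic inequality gives $\|\Phi\|_2\le\frac32\E^{1/2}$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:main}

In this section we take Theorem~\ref{thm:transport} for granted and translate $\W$ so that $x_\W=0$.

\subsection{Proof of Theorem~\ref{thm:main}}
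Let $\|f\|_\infty\le1$. By Proposition~\ref{prop:resolvent}, Theorem~\ref{thm:transport}, and \eqref{eq:KJ},
\[
\|u_\W^f-u_B^f\|_2^2\le\frac94\,\E\le\frac94\,C_n\delta\le\frac{9\,C_n\,\omega_n}{8n\lambda_1(B)}\big(\lambda_1(\W)-\lambda_1(B)\big).
\]
This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:efn}}
For a bounded open set $U$, regard $G_U=(-\Delta_U)^{-1}$ as a compact self-adjoint operator on $L^2(\R^n)$. Its nonzero eigenvalues are $\mu_j(U)=1/\lambda_j(U)$. Let $\e=\|G_\W-G_B\|_{L^\infty\to L^2}$. By Theorem~\ref{thm:main}, it is enough to find a normalized $v$ in the $\lambda_k(B)$-eigenspace of $B$ with $\|u_{\W,k}-v\|_2\le C\e$. Here and below, $C$ depends only on $n$ and $k$. Since $\|u_{\W,k}-v\|_2\le2$, we may assume that $\e$ is small in terms of $n$ and $k$.

\emph{Step 1: Eigenvalues.} Let $f$ have unit $L^2$ norm and lie in the span of $u_{U,1},\dots,u_{U,k}$. With $t=1/\lambda_k(U)$, we can write $f=e^{t\Delta_U}h$ where $\|h\|_2\le e$. The Dirichlet heat kernel lies below the Gaussian kernel \cite[Example 2.1.8]{Dav}, whose $L^2$ norm is $(8\pi t)^{-n/4}$. Hence
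\begin{equation}\label{eq:sup}
\|f\|_\infty\le C\lambda_k(U)^{n/4}.
\end{equation}
Using this span in the max-min formula for $\mu_k(U')$, we obtain
\[
\mu_k(U')\ge\mu_k(U)-C\lambda_k(U)^{n/4}\e\qquad\text{if }\{U,U'\}=\{\W,B\}.
\]
The choice $U=B$ shows that $\lambda_k(\W)\le2\lambda_k(B)$ for small $\e$. The two choices together then give $|\mu_k(\W)-\mu_k(B)|\le C\e$.

\emph{Step 2: Eigenfunctions.} Let $u=u_{\W,k}$. By Step 1 and \eqref{eq:sup},
\[
\|G_Bu-\mu_k(B)u\|_2\le\|(G_B-G_\W)u\|_2+|\mu_k(\W)-\mu_k(B)|\le C\e .
\]
The distance from $\mu_k(B)$ to the rest of the spectrum of $G_B$ is positive and depends only on $n$ and $k$. So the orthogonal projection $P$ onto its eigenspace satisfies $\|u-Pu\|_2\le C\e$. Choose a normalized $v$ in this eigenspace with $Pu=\|Pu\|_2\,v$. Then $\|u-v\|_2\le\|u-Pu\|_2+1-\|Pu\|_2\le2\|u-Pu\|_2\le C\e$. \qed

\subsection{The asymmetry and the choice of center}

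\begin{remark}\label{rem:asym}
For $0<t<1$ we have $w_B\ge t/(2n)$ on $B_{1-t}$. Lemma~\ref{lem:outside} then gives $|B\setminus\W|\le n\omega_nt+n^2\E/t$, which is trivially true for $t\ge1$ as well. Optimizing in $t$,
\[
|\W\triangle B|^2\le16n^3\omega_n\,\E\le16n^3\omega_nC_n\,\delta .
\]
With \eqref{eq:KJ}, this is the sharp quantitative Faber-Krahn inequality of \cite{BDV,GMR} for bounded sets.
\end{remark}

\begin{remark}\label{rem:center}
The center $\tilde x$ used in \cite{AKN} minimizes $J(a)=\int_\W\tilde q(|x-a|)\,dx$, where $\tilde q$ is $C^2$ and convex, $\tilde q(t)=t^2$ for $t\le100$, and $\tilde q'<250$. Both theorems also hold with this center. We may assume that $\delta$ is small, since the distances being estimated are bounded by a dimensional constant. By Remark~\ref{rem:asym} and the symmetry of $B$, we have $|\na J(0)|\le250|\W\triangle B|\le C\delta^{1/2}$, while $D^2J\ge2|\W\cap B|\,I\ge\omega_nI$ on $B$. Hence $|\tilde x|\le C\delta^{1/2}$. Since $\Pi$ is $1$-Lipschitz, it follows that $\E(\W-\tilde x)\le C\delta$. This is the only property of the center used in the two proofs above.
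\end{remark}

\section{Transport Estimates}\label{sec:transport}

It remains to prove Theorem~\ref{thm:transport}.

\subsection{Two elementary inequalities}
For $t\ge0$, let
\[
g(t)=\frac{t^2}{2(1+t)} .
\]
This function is increasing, convex, and $1$-Lipschitz. It satisfies $g(2t)\le4g(t)$, and therefore $g(s+t)\le2g(s)+2g(t)$.

\begin{lemma}\label{lem:matrix}
If $A$ is a symmetric positive semidefinite $n\times n$ matrix, then $g(\|A-I\|)\le\tr A+1$. If also $\det A=1$, then $g(\|A-I\|)\le\tr A-n$.
\end{lemma}

\begin{proof}
The first claim holds because $g(t)\le t$ and $\|A-I\|\le\tr A+1$. For the second, sum the inequality
\[
\lambda-1-\log\lambda=\int_1^\lambda\frac{s-1}{s}\,ds\ge\frac{(\lambda-1)^2}{2\max\{1,\lambda\}}\ge g(|\lambda-1|)
\]
over the eigenvalues $\lambda$ of $A$, whose logarithms add up to zero.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $z\in C^1(\overline B;\R^n)$ and $\bar z=\fint_Bz$. With $C_0$ as in \eqref{eq:constants},
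\[
\int_Bg(|z-\bar z|)\le C_0\int_B(1-|y|^2)\,g(\|Dz\|)\,dy .
\]
\end{lemma}

\begin{proof}
Let $h=g(\|Dz\|)$. For $y\in B$ and $y'\in B_{1/2}$, the point $p_t=(1-t)y+ty'$ lies in $B_{1-t/2}$. Since $|y-y'|\le2$, Jensen's inequality gives $g(|z(y)-z(y')|)\le4\int_0^1h(p_t)\,dt$. Taking $p_t$ as a new variable, in place of $y$ if $t\le1/2$ and in place of $y'$ if $t>1/2$, we find
\[
\int_B\fint_{B_{1/2}}h(p_t)\,dy'\,dy\le4^n\int_{B_{1-t/2}}h .
\]
A point $p\in B$ lies in $B_{1-t/2}$ only if $t<2(1-|p|)\le2(1-|p|^2)$. So, with $a=\fint_{B_{1/2}}z$, Jensen's inequality and Fubini's theorem yield
\[
\int_Bg(|z-a|)\le8\cdot4^n\int_B(1-|p|^2)\,h(p)\,dp .
\]
Finally, $g(|\bar z-a|)\le\fint_Bg(|z-a|)$, and hence $\int_Bg(|z-\bar z|)\le4\int_Bg(|z-a|)$.
\end{proof}

\subsection{The transport map}
Assume that $x_\W=0$. Let $\rho_0$ be the density of the image of $\chi_\W\,dx$ under $X$, that is,
\[
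\rho_0(X(x))\det DX(x)=\chi_\W(x),
\]
with $\rho_0=0$ outside $B_{2R}$. Note that $\rho_0=\chi_\W$ on $B_R$. Apply Theorem~\ref{thm:brenier} to $\rho_0$ and $\rho_1=\chi_B$, and set
\[
Y=\na\varphi\circ X .
\]
Then $Y$ pushes $\chi_\W\,dx$ forward to $\chi_B\,dy$, and $X=\na\psi(Y)$ almost everywhere in $\W$. We need two facts about $Y$. The first is a weak form of $\dv Y\ge n$.

\begin{lemma}\label{lem:div}
We have $-\int_\W Y\cdot\na w\ge nT(\W)$.
\end{lemma}

\begin{proof}
The Monge-Amp\`ere equation gives $\det\big(\na^2\varphi(X)\,DX\big)=1$ almost everywhere in $\W$. This product is similar to the positive semidefinite matrix $DX^{1/2}\,\na^2\varphi(X)\,DX^{1/2}$. By the arithmetic-geometric mean inequality, its trace is at least $n$.

The fields $Y_\e=\na\varphi_\e\circ X$ are $C^1$ and uniformly bounded, and they converge to $Y$ almost everywhere. We have $\dv Y_\e=\tr\big(D^2\varphi_\e(X)\,DX\big)\ge0$. By \eqref{eq:mollify} and Lebesgue differentiation, $\liminf_{\e\to0}\dv Y_\e\ge n$ almost everywhere in $\W$. Since $0\le w\in H^1_0(\W)$, Fatou's lemma gives
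\[
-\int_\W Y\cdot\na w=\lim_{\e\to0}\int_\W w\dv Y_\e\ge n\int_\W w .\qedhere
\]
\end{proof}

The second is the first inequality in \eqref{eq:idea}.

\begin{lemma}\label{lem:coercive}
With $C_1$ as in \eqref{eq:constants}, we have $\int_\W|X-Y|^2\le C_1\int_\W(X-Y)\cdot Y$.
\end{lemma}

\begin{proof}
Let $z(y)=\na\psi(y)-y$. Then $X-Y=z(Y)$, so the claim is that
\begin{equation}\label{eq:goal}
\int_B|z|^2\le C_1\int_Bz\cdot y\,dy .
\end{equation}
We have $|z|\le2R+1$ almost everywhere in $B$, and $\int_Bz=\int_\W X-\int_By\,dy=0$ by \eqref{eq:center}.

Let $F$ be the complement in $\R^n$ of $\{y\in B:|\na\psi(y)|<R\}$. Since $\rho_0$ takes only the values $0$ and $1$ on $B_R$, the Monge-Amp\`ere equation for $\psi$ forces $\det\na^2\psi=1$ almost everywhere outside $F$. By Lemma~\ref{lem:matrix},
\[
g(\|\na^2\psi-I\|)\le\tr\na^2\psi-n+(n+1)\chi_F\qquad\text{a.e. in }\R^n .
\]
We convolve this with $\eta_\e$ and use that $A\mapsto g(\|A-I\|)$ is convex. Adding the matrix $P_\e\ge0$ from \eqref{eq:mollify} for $\psi$ increases the left-hand side by at most $\|P_\e\|\le\tr P_\e$. Thus $z_\e=\na\psi_\e-y$ satisfies
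\[
g(\|Dz_\e\|)\le\dv z_\e+(n+1)\,\chi_F*\eta_\e .
\]
Now apply Lemma~\ref{lem:poincare} to $z_\e$, noting that $\int_B(1-|y|^2)\dv z_\e=2\int_Bz_\e\cdot y$. As $\e\to0$, dominated convergence and $\int_Bz=0$ give
\[
\int_Bg(|z|)\le2C_0\int_Bz\cdot y\,dy+(n+1)C_0\,|F\cap B| .
\]
Almost everywhere on $F\cap B$ we have $|z|\ge R-1\ge1$, and so $g(|z|)\ge(R-1)/4=2(n+1)C_0$. The last term is therefore at most half of the left-hand side, and $\int_Bg(|z|)\le4C_0\int_Bz\cdot y$. Finally, $|z|\le2R+1$ implies $|z|^2\le4(R+1)\,g(|z|)$, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transport}}
All norms here are in $L^2(\W)$. Since $\int_\W|Y|^2=\int_B|y|^2=n^2T(B)$, Lemma~\ref{lem:div} gives
\begin{equation}\label{eq:SV}
\|Y+n\na w\|^2\le n^2T(B)-2n^2T(\W)+n^2T(\W)=n^2\delta .
\end{equation}
By the same lemma and $\dv X\le n$,
\[
\int_\W(X-Y)\cdot\na w\ge-\int_\W w\dv X+nT(\W)\ge0 .
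\]
Combining this with Lemma~\ref{lem:coercive} and \eqref{eq:SV}, we obtain
\[
\|X-Y\|^2\le C_1\int_\W(X-Y)\cdot Y\le C_1\int_\W(X-Y)\cdot(Y+n\na w)\le C_1\,n\,\delta^{1/2}\,\|X-Y\| .
\]
Hence $\|X-Y\|\le C_1n\,\delta^{1/2}$. The projection $\Pi$ is $1$-Lipschitz, with $\Pi\circ X=\Pi$ and $\Pi\circ Y=Y$ on $\W$. So $|\Pi-Y|\le|X-Y|$, and
\[
n\,\E^{1/2}=\|n\na w+\Pi\|\le\|n\na w+Y\|+\|X-Y\|\le(1+C_1)\,n\,\delta^{1/2}.
\]
This proves the theorem with $C_n=(1+C_1)^2$. \qed

\appendix

\section{Right-hand sides in $L^p$}\label{app}

\begin{proposition}
For every $p>n$, Theorem~\ref{thm:main} holds with $L^p$ in place of $L^\infty$, with the same point $x_\W$ and a constant depending on $n$ and $p$.
\end{proposition}

\begin{proof}
Let $x_\W=0$, and let $C$ and $M$ denote constants depending on $n$ and $p$. By Theorem~\ref{thm:transport} and \eqref{eq:KJ}, it suffices to show that $\|u_\W^f-u_B^f\|_2\le C\E^{1/2}$ when $\|f\|_p\le1$. By linearity and density we may take $f$ bounded and nonnegative. Write $f=f_1+f_2$ with $f_1=f\chi_B$, so that $u_B^f=u_B^{f_1}$.

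\emph{Step 1: The part outside $B$.} For every $t>0$ we have $2f_2\le t\chi_{\R^n\setminus B}+f^2/t$. Applying $(-\Delta_\W)^{-1}$ and optimizing in $t$ at each point gives
\[
(u_\W^{f_2})^2\le u_\W^{f^2}\,u_\W^{\chi_{\R^n\setminus B}} .
\]
Since $f^2\in L^{p/2}$ with $p>n$, \cite[Theorem 8.16]{GT} gives $u_\W^{f^2}\le C$. By the symmetry of the resolvent, the second factor has integral $\int_{\W\setminus B}w$. Lemma~\ref{lem:outside} therefore yields $\|u_\W^{f_2}\|_2^2\le C\E$.

\emph{Step 2: A barrier.} Let $H\in w_B+H^1_0(\W)$ be harmonic in $\W$, and let $s=(w_B-w)^+$. Then $H-s\in H^1_0(\W)$, and testing the equation of $H$ with $H-s$ gives $\|\na(H-s)\|_2\le\|\na s\|_{L^2(\W)}\le\E^{1/2}$. Also $s\le|w-w_B|\le\Phi$. The Faber-Krahn inequality and Proposition~\ref{prop:resolvent} now give $\|H\|_2\le C\E^{1/2}$.

\emph{Step 3: The part inside $B$.} By the $W^{2,p}$ estimate on the ball \cite[Chapter 9]{GT} and the embedding $W^{2,p}(B)\subset C^1(\overline B)$, we have $0\le u_B^{f_1}\le Mw_B$. Let $h$ be either $f_1$ or $M\chi_B-f_1$. In both cases $0\le u_B^h\le Mw_B$. The outer normal derivative of $u_B^h$ on $\partial B$ is then nonpositive, so $-\Delta u_B^h\le h$ weakly in $\R^n$.

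It follows that $u_B^h-u_\W^h-MH$ is subharmonic in $\W$. It lies below $M(w_B-H)-u_\W^h\in H^1_0(\W)$, so it is nonpositive by the maximum principle. Since $u_\W^{\chi_B}\le w$, the two choices of $h$ give
\[
-MH\le u_\W^{f_1}-u_B^{f_1}\le M(H+w-w_B).
\]
By Step 2 and Proposition~\ref{prop:resolvent}, both bounds have $L^2$ norm at most $C\E^{1/2}$. Together with Step 1, this completes the proof.
\end{proof}

\end{document}
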